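\documentclass[pre,aps,onecolumn,showpacs]{revtex4-2}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\prt}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\ou}{\overline{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Propagation of generalized Korteweg-de Vries solitons along large-scale waves
through the stability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The motion of a generalized Korteweg-de Vries (gKdV) soliton along a wave of large length $\eps^{-1}$ is
usually described by a relation between its velocity and the local value of the background. We show that
a smooth wave can carry a stable soliton to its stability threshold, where any such relation fails,
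and we find the law of motion through this point. The velocity follows the logarithmic derivative of the Airy
function. After a delay of order $\eps^{-1/3}$, fixed by the first zero of this function, it changes
by an amount which does not vanish with $\eps$. These results are proved for solutions of the gKdV equation
with a general increasing nonlinearity, and the errors in the soliton's position and in the delay are
$O(\ln(1/\eps))$. For the nonlinearity $u^{\ga}$ with any integer $\ga\geq5$, every stable soliton on a positive
background undergoes this transition if it descends a sufficiently deep slope.
\end{abstract}

\pacs{05.45.Yv, 47.35.Fg}

\maketitle

\section{Introduction}

A soliton which is narrow compared with the wave it travels on can be regarded as a particle. This picture was
developed for Korteweg-de Vries (KdV) type equations by asymptotic methods \cite{mo-81} and, more recently, within
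the Whitham modulation theory \cite{maiden-18,acehl-23}. For the generalized KdV (gKdV) equation
\begin{equation}\label{gkdv}
  u_t+V_0(u)u_x+u_{xxx}=0
\end{equation}
the background $\ou(x,t)$ varies at distances $\sim\eps^{-1}\gg1$ and obeys the Hopf equation
\begin{equation}\label{hopf}
  \ou_t+V_0(\ou)\ou_x=0,
\end{equation}
and the problem is to find the soliton's velocity $V$. Kamchatnov and Shaykin \cite{ks-23} continued the theory
of wave packets to imaginary wave numbers, in the spirit of El's method \cite{el-05}, and obtained
\begin{equation}\label{ks}
  V=\tfrac13V_0(\ou)+\mathrm{const}.
\end{equation}
This Hamiltonian approach has since been applied to other equations \cite{kamch-24,shaykin-26}.
For non-integrable equations, relations of the type (\ref{ks}) are in general approximate, as Congy {\it et al.}
\cite{congy-25} demonstrated for the Serre-Green-Naghdi system. The consistent adiabatic law is given by the
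soliton limit of the Whitham equations, found for a class of equations including (\ref{gkdv}) by Benzoni-Gavage,
Mietka and Rodrigues \cite{bmr-21}. In terms of the soliton's mass $M(V,\ou)$ and momentum $P(V,\ou)$ it can be
written as
\begin{equation}\label{adiab}
  \frac{dV}{d\ou}=\frac{\ka^2M_V}{P_V},\qquad \ka^2=V-V_0(\ou),
\end{equation}
where subscripts denote partial derivatives. Adiabatic laws for solitons in slowly varying external media have
been justified rigorously in Refs.~\cite{ds-06,holmer-11,munoz-11,hm-26}.

These descriptions of a soliton's motion require that it remain stable, which for Eq.~(\ref{gkdv}) means $P_V>0$
\cite{bss-87}. However, the background changes the soliton's parameters and can bring them to the threshold
$P_V=0$, where Eq.~(\ref{adiab}) is singular. The threshold has been studied on a constant background.
Pelinovsky and Grimshaw \cite{pg-96} constructed an asymptotic theory of weakly unstable solitons and their
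radiation. Comech, Cuccagna and Pelinovsky \cite{ccp-07} proved, under spectral and non-degeneracy assumptions,
that the threshold soliton is nonlinearly unstable, and related this to a saddle-node bifurcation.

In this paper we follow a solution of Eq.~(\ref{gkdv}) from a stable soliton up to the threshold and through it.
If the adiabatic trajectory reaches the threshold velocity $V_*$ at the moment $t_*$, then near this moment
\begin{equation}\label{airy0}
  V-V_*\approx-\frac{M_V^2}{P_{VV}}\,\Om\,\frac{\Ai'(-\Om(t-t_*))}{\Ai(-\Om(t-t_*))},\qquad
  \Om^3=-\frac{2\ka^4P_{VV}}{M_V^3}\,\ou_x,
\end{equation}
with all coefficients taken at the threshold point. The velocity thus depends on the slope of the background as
well as on its value, and it jumps at $t\approx t_*+2.338/\Om$. The Airy function is well known in slow passage
through a fold of an ordinary differential equation \cite{haberman-79,ksz-01}. Our task is to derive
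Eq.~(\ref{airy0}) from the gKdV equation with error estimates, controlling the radiation emitted during the whole
time $\sim\eps^{-1}$. We are not aware of an earlier treatment of this problem. We use the weighted
spaces of Pego and Weinstein \cite{pw-94} and an identity of Martel and Merle \cite{mm-08}, and we need no
assumptions on the spectrum of the linearized equation.

\section{Motion of gKdV soliton along a background wave}\label{sec2}

Let $V_0$ be a smooth function on the real axis, $f'=V_0$, and $G(u,z)=f(u+z)-f(u)-V_0(u)z$.
A soliton $u=\ou+Q(y)$, $y=x-Vt$, on a constant background satisfies
\begin{equation}\label{profile}
  Q''=\ka^2Q-G(\ou,Q),\qquad Q'^2=Q^2[\ka^2-h(Q)],\qquad
  h(q)=2\int_0^1(1-r)[V_0(\ou+rq)-V_0(\ou)]dr.
\end{equation}
We call the pair $\theta=(V,\ou)$ admissible if $h(A)=\ka^2>0$ for some amplitude $A>0$ and $V_0'>0$ on
$[\ou,\ou+A]$. Then $h'>0$ on $[0,A]$, and $Q(y;\theta)$ is positive, even, decreasing for $y>0$ and smooth in
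$\theta$, with tails $\propto e^{-\ka|y|}$. We write $\la g_1,g_2\ra=\int g_1g_2dy$, denote the $L^2$ norm by
$\|\cdot\|$, and put
$$
  M=\int Q\,dy,\qquad P=\frac12\int Q^2dy,\qquad L=-\prt_y^2+V-V_0(\ou+Q).
$$
Integration and differentiation of the first equation (\ref{profile}) give
\begin{equation}\label{Lid}
  \int G(\ou,Q)dy=\ka^2M,\qquad LQ'=0,\qquad LQ_V=-Q,\qquad L(Q_{\ou}+1)=\ka^2.
\end{equation}
Pairing the last relation with $Q_V$, we get $P_{\ou}+M=-\ka^2M_V$, that is,
\begin{equation}\label{form}
  dP+M\,d\ou=P_V\,dV-\ka^2M_V\,d\ou.
\end{equation}

This differential form never vanishes. Indeed, the $V$-derivative of the second equation (\ref{profile}) reads
$(Q_V/Q')'=Q^2/(2Q'^2)$, and $Q_V(0)=1/h'(A)>0$. Hence $Q_V/Q'$ increases from $-\infty$ to $+\infty$ on
$y>0$, so that $Q_V$ is positive for $|y|$ less than some $y_0$ and negative for $|y|>y_0$. Therefore
$P_V-Q(y_0)M_V=\int[Q-Q(y_0)]Q_Vdy>0$, and
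\begin{equation}\label{MV}
  M_V<0\quad\text{whenever}\quad P_V=0.
\end{equation}

Now let $\ou(x,0)=\ou_0(\eps x)$, where $\ou_0$ differs from a constant by a smooth function with compact support.
Then $\ou$ depends only on $X=\eps x$ and $T=\eps t$, and we always work in a fixed interval of $T$ which ends before the
wave breaks. Let $U(x,t)$ be the solution of Eq.~(\ref{gkdv}) with the same initial data. The difference
$r=U-\ou$ obeys
$$
  r_T+[f(\ou+r)-f(\ou)]_X+\eps^2r_{XXX}=-\eps^2\ou_{XXX}.
$$
The term $r_{XXX}$ drops out of the $H^k$ energy estimates, so Gronwall's inequality gives $U-\ou=O(\eps^2)$
together with all $X$-derivatives (cf.~\cite{mr-13}). We study the solution of Eq.~(\ref{gkdv}) with
\begin{equation}\label{init}
  u(x,0)=\ou_0(\eps x)+Q(x;\theta_{\rm in}),\qquad \theta_{\rm in}=(V_{\rm in},\ou_0(0)).
\end{equation}
From Kato's theory \cite{kato-83} we use the facts that such a solution remains smooth as long as the $H^1$
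norm of $u-\mathrm{const}$ is bounded, and that it keeps its exponential decay at $x\to+\infty$.

Since both $u$ and $U$ solve Eq.~(\ref{gkdv}), we have the exact balance
\begin{equation}\label{balance}
  \frac{d}{dt}\,\frac12\int(u-U)^2dx=-\int U_x\,G(U,u-U)\,dx.
\end{equation}
If we formally replace $u-U$ by $Q$ and note that $d\ou/dt=\ka^2\ou_x$ along the soliton's path, we obtain
$dP+Md\ou=0$, which is Eq.~(\ref{adiab}). We denote by $\theta_{\ad}(t)=(V_{\ad},\ou(x_{\ad},t))$ and $x_{\ad}(t)$
the trajectory defined by Eq.~(\ref{adiab}) together with $\dot x_{\ad}=V_{\ad}$, $x_{\ad}(0)=0$,
$\theta_{\ad}(0)=\theta_{\rm in}$.

To compare this law with Eq.~(\ref{ks}), consider $Y=\int_0^A\sqrt{\ka^2-h}\,dq$, for which $Y_V=M/4$. Adding to
$Y$ its expression obtained by integration by parts, we find
$4Y=\ka^2M+\int_0^A(qh'-2h)(\ka^2-h)^{-1/2}dq$. If $V_0$ is at most quadratic, then $qh'-2h=-qV_0'(\ou)/3$, and
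differentiation in $V$ gives $\ka^2M_V=P_VV_0'/3$. In this case Eqs.~(\ref{ks}) and (\ref{adiab}) coincide.
Near a threshold they disagree even in sign, since by (\ref{MV}) the slope $dV/d\ou$ tends to $-\infty$ as
$P_V\to+0$.

We can now formulate our result. We make two assumptions.
\begin{itemize}
\item[(A)] The adiabatic trajectory is admissible and has $P_V>0$ for $0\leq t<t_*=T_*/\eps$. At the moment $t_*$,
which precedes the wave breaking, it arrives at a point $x_*$ with admissible parameters $\theta_*=(V_*,\ou_*)$
for which $P_V=0$.
\item[(B)] The arrival is non-degenerate: $P_{VV}(\theta_*)\neq0$ and $\ou_x(x_*,t_*)\neq0$.
\end{itemize}
Both are verified for power nonlinearities in Sec.~\ref{sec6}. With all quantities taken at the arrival point, we put
\begin{equation}\label{const}
  \alpha=-\frac{P_{VV}}{M_V^2},\qquad \Om^3=\frac{2\alpha\ka^4\ou_x}{M_V},\qquad
  R(s)=\frac{\Ai'(-s)}{\Ai(-s)}\quad(s<s_0),\qquad \ell=\ln\frac1\eps,
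\end{equation}
where $-s_0=-2.338\ldots$ is the first zero of $\Ai$. We shall see that $\Om$ is positive; it is proportional to
$\eps^{1/3}$. We also write $\|g\|_a=\|e^{ay}g\|$, with a small $a>0$ fixed in Sec.~\ref{sec4}.

Fix $S>0$ and a sufficiently small $\delta>0$. We shall prove that for all sufficiently small $\eps$ the solution
exists up to a moment $t_\delta>t_*$ and has the form
\begin{equation}\label{decomp}
  u=U(x,t)+Q(y;\theta(t))+z(y,t),\qquad y=x-x_s(t),\qquad \theta=(V(t),\ou_s(t)),\qquad \ou_s=\ou(x_s,t),
\end{equation}
with the following properties, in which the constants do not depend on $\eps$ or $\delta$.

(i) For $0\leq t\leq t_*$ the motion is adiabatic with the accuracy
\begin{equation}\label{res1}
  |V-V_{\ad}|\leq\frac{C}{t_*-t+\eps^{-1/3}},\qquad |x_s-x_{\ad}|\leq C\ell,\qquad \|z\|_{H^1}^2\leq C\eps\ell.
\end{equation}

(ii) For $t_*-S/\Om\leq t\leq t_\delta$ the law of motion is
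\begin{equation}\label{res2}
  \alpha(V-V_*)=\Om R\bigl(\Om[t-t_*+O(\ell)]\bigr),\qquad x_s=x_*+V_*(t-t_*)+O(\ell),
\end{equation}
and the radiation satisfies
\begin{equation}\label{res3}
  \|z\|^2_{H^1}\leq C(\eps\ell+|V-V_*|^3),\qquad \|z-\dot V\varphi\|_a\leq C(\eps+|V-V_*|^3).
\end{equation}
Here $\varphi(y)$ is a fixed shelf profile with $\varphi(+\infty)=0$ and $\varphi(-\infty)=-M_V/\ka^2$.

(iii) At the final moment
\begin{equation}\label{res4}
  \alpha[V(t_\delta)-V_*]=\delta,\qquad t_\delta=t_*+\frac{s_0}{\Om}+O(\ell).
\end{equation}

Between $t_*$ and $t_\delta$ the background under the soliton changes only by $O(\eps^{2/3})$, whereas the velocity
changes by a finite amount. Consequently, no continuous relation $V=V(\ou)$ can describe this motion. The height
of the pulse also changes by an amount $\sim\delta$, since $z=O(\delta^{3/2})$ uniformly in $x$. The proof
occupies the next three sections.

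\section{Linearized equation}\label{sec3}

Here $\theta$ is a fixed admissible pair with $P_V\geq0$. Small perturbations of the soliton evolve with the
operator $\cA=\prt_yL$, which we consider in the space $L^2_a$ with the norm $\|\cdot\|_a$, $0<a<\ka/2$.

We first show that $\cA$ has no eigenvalues $\lambda\neq0$ with $\re\lambda\geq0$. Let $\cA\psi=\lambda\psi$ and
$g=L\psi$, so that $g'=\lambda\psi$ and $Lg'=\lambda g$. The exponents $e^{ry}$ possible at infinity satisfy
$\lambda=r(\ka^2-r^2)$. For $r=-c+ik$ we have $\re\lambda=-c(\ka^2-c^2+3k^2)$, so there are no roots in the strip
$-\ka<\re r<0$. Hence $\psi$ decays exponentially at both ends, except for a possible term $\psi_0e^{iky}$ at
$y\to-\infty$ when $\lambda=i\omega$, $\omega=k(\ka^2+k^2)$.

Let $\lambda=i\omega$. As in Ref.~\cite{pw-92}, we use the energy flux
$\frac12|g|^2-\omega\operatorname{Im}(\psi\bar\psi')$, which does not depend on $y$. It vanishes at $+\infty$ and
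tends to $|\psi_0|^2[\frac12(\ka^2+k^2)^2+\omega k]$ at $-\infty$, so $\psi_0=0$. Following Martel and Merle
\cite{mm-08}, we introduce the bounded function $\chi=-Q'/Q$. By Eq.~(\ref{profile}), $\chi'=Qh'(Q)/2>0$, and the
equation $LQ'=0$ becomes $\chi''-3\chi\chi'+\chi^3=\chi[V-V_0(\ou+Q)]$. With its help, integration by parts gives
their identity
\begin{equation}\label{virial}
  \re\int\chi\,\bar g\,Lg'\,dy=-\frac32\int\chi'\,|g'+\chi g|^2dy.
\end{equation}
The left-hand side equals $\re\lambda\int\chi|g|^2dy=0$. Hence $g\propto Q$ and $\lambda g=Lg'=0$, so $\psi=0$.

Let $\re\lambda>0$. The number $\la\psi,\bar g\ra$ is real, while $\lambda\la\psi,\bar g\ra=\la g',\bar g\ra$ is
imaginary, so $\la\psi,L\bar\psi\ra=0$. Also $\lambda\la\psi,Q\ra=-\la\psi,LQ'\ra=0$. In view of (\ref{Lid}) and
$\la LQ_V,Q_V\ra=-P_V\leq0$, the quadratic form of $L$ is non-positive on the three-dimensional span of
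$\psi,Q_V,Q'$. This is impossible, because $Q'$ has one zero and so, by Sturm's theorem, the non-positive spectrum
of $L$ consists of two simple eigenvalues.

We turn to $\lambda=0$ (cf.~\cite{pw-94,ccp-07}). The kernel of $\cA$ is spanned by $Q'$, since the second solution
of $L\psi=0$ grows at both ends. Further, $\cA Q_V=-Q'$, and the range of $\cA$ is orthogonal to $Q$. If
$P_V=\la Q,Q_V\ra>0$, the Jordan chain therefore ends at $Q_V$. If $P_V=0$, we put $g_0=-\int_y^\infty Q_Vdy$ and
solve $L\varphi=g_0$. The equation for $\varphi-g_0/\ka^2$ has an exponentially decaying right-hand side orthogonal
to $Q'$, so it has a decaying solution. Thus $\cA\varphi=Q_V$, $\varphi(-\infty)=-M_V/\ka^2$, and
\begin{equation}\label{K}
  K\equiv\la Q,\varphi\ra=-\la Q_V,g_0\ra=-\int g_0g_0'\,dy=\tfrac12M_V^2.
\end{equation}
By (\ref{MV}) we have $K>0$, so the chain ends at $\varphi$. We add to $\varphi$ multiples of $Q'$ and $Q_V$ to make
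it orthogonal to both these functions. This preserves Eq.~(\ref{K}) and the limits of $\varphi$, and changes
$\cA\varphi$ only by a multiple of $Q'$.

Let $\Pi$ be the spectral projection which annihilates this two- or three-dimensional generalized kernel. Then, for
some $\beta>0$,
\begin{equation}\label{decay}
  \|e^{t\cA}\Pi g\|_a\leq Ce^{-\beta t}\|g\|_a,\qquad
  \|e^{t\cA}\Pi\prt_yg\|_a\leq Ct^{-1/2}e^{-\beta t}\|g\|_a.
\end{equation}
Indeed, the symbol of $\cA_\infty=\prt_y(\ka^2-\prt_y^2)$ in $L^2_a$ has the real part $-a(\ka^2-a^2+3k^2)$, so
$e^{t\cA_\infty}$ obeys both bounds without $\Pi$. Duhamel's formula
$$
  e^{t\cA}=e^{t\cA_\infty}-\int_0^te^{(t-t')\cA_\infty}\prt_y[V_0(\ou+Q)-V_0(\ou)]e^{t'\cA}dt'
$$
transfers them to $e^{t\cA}$ for $t\leq1$. The integral converges in norm and is a compact operator, because the
integrand contains the product of a Fourier multiplier and a function which both vanish at infinity. Thus the
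semigroup is quasi-compact. For such a semigroup the spectrum of the generator in $\re\lambda\geq0$ consists of
finitely many eigenvalues of finite multiplicity, and the evolution on the complementary spectral subspace decays
exponentially (Ref.~\cite{en-00}, Sec.~V.3). The only such eigenvalue is zero, and (\ref{decay}) follows.

\section{Radiation emitted by the soliton}\label{sec4}

We fix $x_s$ and $V$ in Eq.~(\ref{decomp}) by the conditions
\begin{equation}\label{orth}
  \la z,Q'\ra=\la z,Q_V\ra=0.
\end{equation}
Since $Q'$ and $Q_V$ are nonzero and mutually orthogonal, the implicit function theorem applies for small $z$
and $\eps$ whatever the value of $P_V$. At $t=0$ we have $z=0$. In this section we suppose that, up to the moment considered,
$\|z\|_{H^1}$ is less than a small constant and $\theta$ stays in a small compact neighborhood of the adiabatic
arc. Both conditions are checked in Sec.~\ref{sec5}. Let $\ka\geq2\ka_0>0$ in this neighborhood. Then $Q$ and its
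derivatives, multiplied by any power of $y$, are $O(e^{-\ka_0|y|})$.

Let $\xi(x,t)$ be the label of the characteristics of Eq.~(\ref{hopf}), that is, $\xi_t+V_0(\ou)\xi_x=0$ and
$\xi(x,0)=x$. Before the breaking we have $J^{-1}\leq\xi_x\leq J$ with a constant $J\geq1$, and the higher
$x$-derivatives of $\xi$ are $O(\eps)$. We take $a=\ka_0/(6J^3)$ and define
\begin{equation}\label{nEb}
  n(t)=\|e^{-a|y|}z\|,\qquad E(t)=\eps+\int_0^tn^2dt',\qquad b(t)=\la Q,z\ra.
\end{equation}

Put $W=U+Q$ and $Z(x,t)=z(x-x_s,t)$. Then
\begin{equation}\label{Z}
  Z_t+[Z_{xx}+f(W+Z)-f(W)]_x=-F,\qquad
  F=-(\dot x_s-V)Q'+\dot VQ_V+\dot{\ou}_sQ_{\ou}+\prt_xF_0,
\end{equation}
where $F_0=f(U+Q)-f(U)-f(\ou_s+Q)+f(\ou_s)$ and $\dot{\ou}_s=[\dot x_s-V_0(\ou_s)]\ou_x$. Because
$|U-\ou_s|\leq C\eps(1+|y|)$, the function $F_0$ and its $x$-derivatives are $O(\eps e^{-\ka_0|y|})$.
Differentiating (\ref{orth}) in time, we find that $\la F,Q'\ra$ and $\la F,Q_V\ra$ are
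$O(n(1+|\dot x_s|+|\dot V|))$. Hence
\begin{equation}\label{mod}
  |\dot x_s-V|+|\dot V|\leq C(\eps+n),\qquad |\dot{\ou}_s|\leq C\eps.
\end{equation}
Consequently $|F|+|F_{xx}|\leq C(\eps+n)e^{-\ka_0|y|}$ and $|W_x|+|W_t|\leq C(\eps+e^{-\ka_0|y|})$.

The total amount of radiation is controlled by two identities which follow from Eq.~(\ref{Z}):
\begin{equation}\label{L2}
  \frac{d}{dt}\,\frac12\int Z^2dx=-\int[W_xG(W,Z)+FZ]\,dx,
\end{equation}
$$
  \frac{d}{dt}\int\Bigl\{\frac{Z_x^2}2-\int_0^Z[f(W+r)-f(W)]dr\Bigr\}dx
  =\int\bigl\{-W_tG(W,Z)+F_{xx}Z+F[f(W+Z)-f(W)]\bigr\}dx.
$$
Both right-hand sides are $O(\eps\|z\|^2+n^2+\eps^2)$. Since $\eps t$ is bounded, the first identity and Gronwall's
inequality give $\|z\|^2\leq CE$, and then the second one gives
\begin{equation}\label{H1}
  \|z\|^2_{H^1}\leq CE.
\end{equation}

Next we subtract Eq.~(\ref{L2}) from Eq.~(\ref{balance}) and use
$G(U,Q+Z)=G(U,Q)+G(W,Z)+[V_0(W)-V_0(U)]Z$. All non-localized terms cancel:
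$$
  \frac{d}{dt}(P+b)=-\int U_x\bigl\{G(U,Q)+[V_0(W)-V_0(U)]Z\bigr\}dx+\int[Q'G(W,Z)+FZ]\,dx.
$$
By (\ref{Lid}) and (\ref{mod}), the right-hand side equals $-M\dot{\ou}_s+O(\eps^2+n^2)$. With (\ref{form}) this gives
\begin{equation}\label{bdot}
  \dot b+P_V\dot V-\ka^2M_V\dot{\ou}_s=O(\eps^2+n^2).
\end{equation}
The form (\ref{form}) has no zeros, so near the adiabatic arc, including its end $\theta_*$, it has a smooth
integrating factor $\mu>0$. Thus $dI=\mu(dP+Md\ou)$, where $I(\theta)=0$ on the arc. We multiply (\ref{bdot}) by
$\mu$, note that $\dot\mu b=O(\eps^2+n^2)$, and integrate:
\begin{equation}\label{inv}
  I(\theta)+\mu(\theta)b=O(E).
\end{equation}

It remains to estimate $n$. The weight $e^{ay}$ alone is not sufficient for this, because far from the soliton the
background flow can be faster than the soliton. We therefore use weights adapted to this flow,
$$
  \rho_\pm=\exp\{2a_\pm[\xi(x,t)-\xi(x_s,t)]\},\qquad a_+=2aJ,\qquad a_-=\frac{a}{2J},\qquad
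  N^2=\int(\rho_++\rho_-)Z^2dx.
$$
We have $\rho_+\geq e^{4ay}$ for $y>0$ and $\rho_-\geq e^{ay}$ for $y<0$, so
\begin{equation}\label{nN}
  n\leq\|(1+|y|)z\|_a\leq CN.
\end{equation}
For either weight Eq.~(\ref{Z}) yields
$$
  \frac{d}{dt}\int\rho Z^2dx=\int\bigl\{\rho_t+[V_0(W)+O(Z)]\rho_x+\rho_{xxx}\bigr\}Z^2dx
  -3\int\rho_xZ_x^2dx-2\int\rho[W_xG(W,Z)+FZ]dx.
$$
Here $0<\rho_x\leq C\rho$, and on the whole axis
$$
  \rho_t+V_0(\ou)\rho_x=-2a_\pm\xi_x(x_s,t)[\dot x_s-V_0(\ou_s)]\rho\leq-\frac{2a_\pm\ka_0^2}{J}\rho,\qquad
  \rho_{xxx}\leq(8a_\pm^3J^3+C\eps)\rho.
$$
By the choice of $a$ we have $8a_\pm^3J^3\leq a_\pm\ka_0^2/J$. Each of the remaining terms either has a small factor
$\eps+\|z\|_{H^1}$ or contains $e^{-\ka_0|y|}$. Since $\rho^{1/2}\leq e^{\ka_0|y|/3}$, the terms of the second kind
are bounded by $CN(\eps+n)$. Decreasing $\beta$ if necessary, we get
\begin{equation}\label{Ndot}
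  \frac{dN^2}{dt}\leq-2\beta N^2+CN(\eps+n).
\end{equation}

Now we fix a point $\theta_0$ of the adiabatic arc and consider an interval $t\geq t_0$ on which
$$
  \sigma(t)\equiv|\theta(t)-\theta_0|+E^{1/2}(t)\leq\delta_0.
$$
Let $\eps_0=\eps+N(t_0)$. We claim that, if $\delta_0$ is small enough, then
\begin{equation}\label{stable}
  N\leq C_0\eps_0\qquad\text{if }P_V(\theta_0)>0,
\end{equation}
\begin{equation}\label{crit}
  N\leq C_0(\eps_0+|b|),\qquad |K\dot V-b|+\|z-\dot V\varphi\|_a\leq C_0(\eps_0+\sigma|b|)
  \qquad\text{if }\theta_0=\theta_*.
\end{equation}
The constants $\delta_0$ and $C_0$ depend on $\theta_0$, but not on $t_0$, $N(t_0)$ or $\eps$.

To prove this, we take $\cA$ and $\Pi$ at $\theta_0$ and denote the corresponding profile by $Q_0$. In the moving frame
Eq.~(\ref{Z}) becomes
\begin{equation}\label{frozen}
  z_t=\cA z+(\dot x_s-V)Q_0'-\dot VQ_{0V}+\prt_yF_1,\qquad \|F_1\|_a\leq C(\eps+\sigma N).
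\end{equation}
Indeed, the change of the coefficients and the nonlinear term contribute $O([\sigma+\eps|y|]\,|z|)$ to $F_1$, which
is estimated by (\ref{nN}). The rest of $F$ is $O(\eps+\sigma n)$ in $L^2_a$, where $\prt_y$ has a bounded inverse.
From (\ref{decay}) we obtain
\begin{equation}\label{duh}
  \|\Pi z(t)\|_a\leq C\eps_0+C\int_{t_0}^t\frac{e^{-\beta(t-t')}}{\sqrt{t-t'}}\,\sigma(t')N(t')\,dt'.
\end{equation}
We expand $z=\Pi z+c_1Q_0'+c_2Q_{0V}+c_3\varphi$, where the last term is present only at the threshold. The conditions
(\ref{orth}) give $|c_1|+|c_2|\leq C(\|\Pi z\|_a+\sigma|c_3|)$. At the threshold, $\Pi z$, $Q_0'$ and $Q_{0V}$ belong to
the range of $\cA$ and are orthogonal to $Q_0$, so $Kc_3=b+O(\sigma n)$. Therefore
\begin{equation}\label{nPi}
  n\leq C(\|\Pi z\|_a+|b|),
\end{equation}
where $|b|$ is omitted if $P_V(\theta_0)>0$.

For a function $g(t)$ put $g^\sharp(t)=\sup_{t_0\leq t'\leq t}e^{-\beta(t-t')/2}|g(t')|$. Equations (\ref{Ndot}),
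(\ref{nPi}) and (\ref{duh}) give
$$
  N^\sharp\leq C(\eps_0+n^\sharp)\leq C(\eps_0+\delta_0N^\sharp+b^\sharp).
$$
In the stable case $b^\sharp$ is absent, and (\ref{stable}) follows. In the threshold case $P_V=O(\sigma)$, so
Eq.~(\ref{bdot}) gives $|\dot b|\leq C(\eps+\delta_0N)$, and hence $b^\sharp\leq|b|+C(\eps+\delta_0N^\sharp)$. Thus
$N^\sharp\leq C(\eps_0+|b|)$, which contains the first inequality (\ref{crit}).

By (\ref{mod}) and (\ref{H1}) we have $|\dot\theta|\leq CE^{1/2}$. Since $E$ does not decrease,
$\sigma(t')\leq C(1+t-t')\sigma(t)$ for $t'\leq t$, and Eq.~(\ref{duh}) now gives
$\|\Pi z\|_a\leq C(\eps_0+\sigma|b|)$. Finally, we substitute (\ref{frozen}) into $d\la z,Q_V\ra/dt=0$. The terms with
$Q_0'$ vanish by parity, and we are left with
$$
  (\dot V-c_3)\la Q_{0V},Q_V\ra=O(\|\Pi z\|_a+\eps+\sigma N).
$$
Together with the estimates of $c_1,c_2,c_3$ this proves the second inequality (\ref{crit}).

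\section{Passage through the stability threshold}\label{sec5}

We divide the motion into three stages. In each of them we assume certain bounds and derive strictly better ones,
so that by continuity they hold throughout the stage. These bounds keep $E$ small and $\theta$ close to the adiabatic
arc. By (\ref{H1}) they also justify the suppositions of Sec.~\ref{sec4} and the continuation of the solution.
We denote $D=x_s-x_{\ad}$ and $\tau=t-t_*$, and write $g_1\asymp g_2$ if $g_1/g_2$ lies between two positive constants.

The first stage is $0\leq t\leq t_1=T_1/\eps$ with a fixed $T_1<T_*$. Assume that
$|\theta-\theta_{\ad}|+E\leq\eps^{1/2}$. By compactness, the stage splits into a finite number of intervals,
independent of $\eps$, on each of which (\ref{stable}) applies. Hence $N=O(\eps)$ and $E=O(\eps)$, and (\ref{inv})
gives $I=O(\eps)$. Here $I_V=\mu P_V$ is bounded away from zero, so $V$ differs by $O(\eps)$ from the adiabatic velocity
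corresponding to $\ou_s$. Then $|\dot D|\leq C\eps(1+|D|)$, and we obtain
\begin{equation}\label{stage1}
  |D|\leq C,\qquad |\theta-\theta_{\ad}|+N+E\leq C\eps\qquad(t\leq t_1).
\end{equation}

For $t\geq t_1$ we use (\ref{crit}) with $t_0=t_1$, so that $\eps_0=O(\eps)$. We introduce the variables
$$
  w=\frac{2\alpha\ka^2}{M_V}(\ou_s-\ou_*),\qquad B=\frac{\alpha b}{K},
$$
with the coefficients taken at $\theta_*$. By (\ref{form}), the curve $I=0$ is given by
$w=-\alpha^2(V-V_*)^2+O(|V-V_*|^3)$. We can therefore choose a smooth coordinate
$v=\alpha(V-V_*)+O((V-V_*)^2)$ in which it is exactly $w=-v^2$. Near $\theta_*$ we have
$$
  I=-\frac{\mu K}{\alpha}[1+O(\sigma)](w+v^2),\qquad P_V=-2Kv+O(v^2+|w|),
$$
so the stable branch is $v<0$. Equations (\ref{crit}), (\ref{inv}) and (\ref{bdot}) take the form
\begin{equation}\label{red}
  \dot v=(1+e_1)B+O(\eps),\qquad B=(1+e_2)(w+v^2)+O(E),\qquad \dot B=(2v+e_3)B+O(\eps),
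\end{equation}
where $|e_1|+|e_2|\leq C_0\sigma$ and $|e_3|\leq C_0(\sigma|v|+|w|+|B|)$. Besides,
\begin{equation}\label{red2}
  \dot E\leq C(\eps^2+B^2),\qquad |\dot x_s-V|\leq C(\eps+|B|).
\end{equation}
The constant $C_0$, enlarged if necessary, does not depend on $T_1$, while the other constants may. We choose first a
small $\delta_0$, then $T_1$ so close to $T_*$ that $|\theta_{\ad}-\theta_*|\leq\delta_0/2$ for $t\geq t_1$, then
$\delta$, and finally $\eps$.

On the adiabatic trajectory $w_{\ad}=-v_{\ad}^2$ is negative for $\tau<0$, vanishes at $\tau=0$, and has there the
derivative $\Om^3\neq0$. Hence $\Om>0$ and
\begin{equation}\label{wad}
  w_{\ad}=\Om^3\tau+O(|\eps\tau|^{3/2}),\qquad |w_{\ad}|\asymp\eps|\tau|.
\end{equation}

Without the error terms, Eqs.~(\ref{red}) reduce to the Riccati equation $\dot v=\Om^3\tau+v^2$. Its solution is
$\Om R(\Om\tau)$, because
$$
  R'(s)=s+R^2(s)=\frac1{\Ai^2(-s)}\int_{-s}^\infty\Ai^2(r)\,dr>0.
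$$
The asymptotics of the Airy function give $R\sim-|s|^{1/2}$ and $R'\sim1/(2|s|^{1/2})$ as $s\to-\infty$, and
$R\sim1/(s_0-s)$ as $s\to s_0$. Also $R<0$ for $s\leq1$. Thus $R$ maps $(-\infty,s_0)$ onto the whole axis, and we
can define $\vartheta$, $H$ and $\Delta$ by
\begin{equation}\label{clock}
  v=\Om R(\Om\vartheta),\qquad H=\frac{dv}{d\vartheta}=\Om^3\vartheta+v^2>0,\qquad \Delta=\Om^3\vartheta-w.
\end{equation}
Here $\vartheta$ is the moment at which the Riccati solution takes the actual value of $v$. Note that $w+v^2=H-\Delta$.

The second stage is $t_1\leq t\leq t_*$. We put $m=(\eps^{2/3}+\eps|\tau|)^{1/2}$ and assume that
\begin{equation}\label{boot2}
  \sigma\leq\delta_0,\qquad E+\eps|D|+|\Delta|\leq\eps^{3/4}.
\end{equation}
At $t_1$ the second sum is $O(\eps)$, since $H$ and $w+v^2$ are $O(\eps)$ there by (\ref{stage1}). As
$|w-w_{\ad}|\leq C\eps|D|$, we have $\Om\vartheta=w_{\ad}/\Om^2+o(1)$. The properties of $R$ and (\ref{wad}) then give
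$$
  v<0,\qquad |v|\asymp m,\qquad H\asymp\eps/m,\qquad \sigma\leq Cm.
$$
From $v^2-v_{\ad}^2=H-\Delta-(w-w_{\ad})$ we get
\begin{equation}\label{vv}
  |v-v_{\ad}|\leq\frac Cm\Bigl(\frac\eps m+|\Delta|+\eps|D|\Bigr).
\end{equation}
This is $o(1)$, so the first bound (\ref{boot2}) improves to $\sigma\leq\delta_0/2+o(1)$.

Further, $|w|\leq v^2+O(\eps^{2/3})$ and $B=O(\eps^{2/3})$, so $|e_3|\leq|v|$ for small $\delta_0$ and $\eps$.
The last equation (\ref{red}) gives $d|B|/dt\leq-|vB|+C\eps$. Since $\eps/m$ increases with time, a large multiple
of it is a supersolution of this inequality. With (\ref{red2}) we obtain
\begin{equation}\label{BE}
  |B|\leq\frac{C\eps}{m},\qquad E\leq C\eps+C\int_{t_1}^t\frac{\eps^2dt'}{m^2}\leq C\eps(1+|\ln m|).
\end{equation}

The expression for $\dot{\ou}_s$ shows that $\dot w=\Om^3+O(\eps m)$. Hence the first two equations (\ref{red})
give
$$
  \dot\Delta=\frac{\Om^3\dot v}{H}-\dot w=-\frac{\Om^3}{H}\bigl[(1+e_1)(1+e_2)\Delta+O(E+mH)\bigr].
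$$
The coefficient of $\Delta$ in the brackets exceeds $1/2$, $mH=O(\eps)$, and $E\geq\eps$ does not decrease. So
$|\Delta|$ decreases whenever it exceeds a certain multiple of $E$, and therefore $|\Delta|\leq CE\leq C\eps/m$.

Now (\ref{red2}), (\ref{vv}) and (\ref{BE}) give $|\dot D|\leq C\eps/m^2+C\eps|D|/m$. The integral of $\eps/m$ over
the stage is bounded, so by Gronwall's inequality
\begin{equation}\label{stage2}
  |D|\leq C(1+|\ln m|),\qquad |v-v_{\ad}|\leq\frac{C\eps}{m^2},\qquad E+\eps|D|+|\Delta|\leq C\eps\ell.
\end{equation}
This improves the second bound (\ref{boot2}). Together with (\ref{stage1}) and (\ref{H1}), it proves (\ref{res1}).
For $-S/\Om\leq\tau\leq0$, Eqs.~(\ref{wad}), (\ref{clock}) and (\ref{stage2}) also give
\begin{equation}\label{window}
  \vartheta=\tau+O(\ell),\qquad x_s=x_*+V_*\tau+O(\ell).
\end{equation}

The third stage begins at $t_*$, where $v=\Om[R(0)+o(1)]$, and ends when $\alpha(V-V_*)=\delta$. We assume that
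\begin{equation}\label{boot3}
  \sigma\leq\delta_0,\qquad H/2\leq\dot v\leq2H.
\end{equation}
At $t_*$ these bounds hold strictly, since $\dot v/H=1+o(1)$ there. Under (\ref{boot3}) the variable $v$ increases,
$H\asymp\Om^2+v^2$, and $dt\asymp dv/H$. Since $\dot\vartheta=\dot v/H\geq1/2$ and $\vartheta<s_0/\Om$, we have
$\tau\leq C/\Om$. The first equation (\ref{red}) gives $|B|\leq CH$, and integration of (\ref{red2}) yields
$$
  E\leq C\eps\ell+C\int H\,dv\leq C(\eps\ell+|v|^3),\qquad
  |x_s-x_*-V_*\tau|\leq C\ell+C\int\frac{|v|+H}{H}\,dv\leq C\ell.
$$
Hence $w=\Om^3\tau+O(\eps\ell+\eps^2\tau^2)=\Om^3\tau+O(\eps\ell)$ and $\sigma\leq C(\Om+|v|)$. Substituting this into
(\ref{red}), we arrive at the Riccati equation with a controlled remainder,
\begin{equation}\label{riccati}
  \dot v=\Om^3\tau+v^2+O(\eps\ell+|v|^3).
\end{equation}
In terms of $\vartheta$ it reads
$$
  \frac{d}{dt}(\vartheta-\tau)=-\frac{\Om^3}{H}(\vartheta-\tau)+\frac{O(\eps\ell+|v|^3)}{H}.
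$$
The first term on the right can only decrease $|\vartheta-\tau|$, so
\begin{equation}\label{shift}
  |\vartheta-\tau|\leq C\ell+C\int_{-1}^{1}\frac{\eps\ell+|v|^3}{(\Om^2+v^2)^2}\,dv\leq C\ell.
\end{equation}
It follows that $|\dot v-H|\leq C(\eps\ell+|v|^3)\leq H/4$ and $\sigma\leq\delta_0/2$ for small $\delta$ and $\eps$.
This improves (\ref{boot3}). As the duration of the stage is bounded by $C/\Om$, the value $\alpha(V-V_*)=\delta$ is
actually reached at some moment $t_\delta$.

Thus (\ref{window}) holds up to $t_\delta$. Replacement of $v$ by $\alpha(V-V_*)$ changes $\vartheta$ by
$O(v^2/H)=O(1)$, and this proves (\ref{res2}). The bounds (\ref{res3}) follow from (\ref{H1}) and (\ref{crit}), since
$\sigma|B|\leq C(\eps+|v|^3)$. Finally, the pole of $R$ gives $\vartheta(t_\delta)=s_0/\Om+O(1/\delta)$. Taking $\eps$
so small that $\ell\geq1/\delta$, we obtain (\ref{res4}) from (\ref{shift}). The proof of (i)--(iii) is complete.

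The second estimate (\ref{res3}) has a simple physical meaning. Behind the soliton there is a shelf of
height $-M_V\dot V/\ka^2$. It leaves the soliton with the relative velocity $\ka^2$ and so compensates the change of the
soliton's mass. The radiation near the soliton is $O(\eps)$ in the first stage, and it grows to
$\sim\eps^{2/3}$ at $t=t_*$.

\section{Power nonlinearity}\label{sec6}

As an application we take the nonlinearity $V_0=6u^\ga$ of Ref.~\cite{ks-23} with an integer $\ga\geq5$. On zero
background all its solitons are unstable \cite{bss-87}. On a background $\ou>0$, which we consider from now on, small
solitons are stable. All pairs with $V>V_0(\ou)$ are admissible, and
$$
  h(q)=\sum_{j=1}^\ga h_jq^j,\qquad h_j=\frac{12\,\ou^{\ga-j}}{(\ga+1)(\ga+2)}\binom{\ga+2}{j+2}.
$$

We first show that for each $\ou$ there is exactly one threshold, and that $P_{VV}<0$ there. Since
$V=V_0(\ou)+h(A)$ and $h'>0$, it is enough to study $P$ as a function of $A$. By (\ref{profile}),
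\begin{equation}\label{PA}
  P=\int_0^1\frac{r\,dr}{\sqrt\Sigma},\qquad M=\frac2A\int_0^1\frac{dr}{\sqrt\Sigma},\qquad
  \Sigma=\sum_{j=1}^\ga h_jA^{j-4}(1-r^j).
\end{equation}
Let $\pi_j$ be the $j$th term of $\Sigma$ divided by $\Sigma$, and let $\la\cdot\ra_r$ denote averaging over $j$ with
these weights. Then
\begin{equation}\label{PAA}
  \frac{dP}{d\ln A}=-\frac12\int_0^1\la j-4\ra_r\frac{r\,dr}{\sqrt\Sigma},\qquad
  \frac{d^2P}{d(\ln A)^2}=-\frac12\int_0^1\Bigl[\la(j-4)^2\ra_r-\frac32\la j-4\ra_r^2\Bigr]\frac{r\,dr}{\sqrt\Sigma}.
\end{equation}
At a critical point of $P$ there is $r_0\in(0,1)$ with $\la j\ra_{r_0}=4$. The corresponding weights $\pi_j^0$ form a
log-concave sequence, as do the binomial coefficients and the numbers $1-r_0^j$. Hence
$\pi_1^0\pi^0_{j+k}\leq\pi^0_j\pi^0_{k+1}$. Summation over $j\geq1$ and $k\geq0$ gives $4\pi_1^0\leq1$, so that
$\la1/j\ra_{r_0}\leq(1+\pi_1^0)/2\leq5/8$.

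For any $r\in(0,1)$ put $\eta_j=\pi_j^0/\pi_j$. Since $1\leq(1-r^j)/(1-r^i)\leq j/i$ for $j\geq i$, the ratio
$\eta_j/\eta_i$ lies between $i/j$ and $j/i$. Therefore
$$
  \la\eta^2\ra_r=\la\eta\ra_{r_0}\la1/\eta\ra_{r_0}
  =\frac12\sum_{i,j}\pi_i^0\pi_j^0\Bigl(\frac{\eta_i}{\eta_j}+\frac{\eta_j}{\eta_i}\Bigr)
  \leq\la j\ra_{r_0}\la1/j\ra_{r_0}\leq\frac52.
$$
Moreover, $\la\eta\ra_r=1$ and $\la(j-4)\eta\ra_r=0$. Bessel's inequality for the constant sequence $1$ and the
orthogonal sequences $j-4$ and $\eta_j$ gives
$$
  \frac{\la j-4\ra_r^2}{\la(j-4)^2\ra_r}\leq1-\frac1{\la\eta^2\ra_r}\leq\frac35<\frac23.
$$
The square bracket in (\ref{PAA}) is thus positive, and every critical point is a non-degenerate maximum. By (\ref{PA}),
$P\to0$ both as $A\to0$ and as $A\to\infty$, so there is exactly one such point.

Next we show that the threshold is reached. With $\zeta=V/V_0(\ou)>1$, scaling gives $P=\ou^{2-\ga/2}\hat P(\zeta)$ and
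$M=\ou^{1-\ga/2}\hat M(\zeta)$. The stable solitons are those with $\zeta<\zeta_*$, where $\hat P'(\zeta_*)=0$.
The law $dP+Md\ou=0$ becomes
\begin{equation}\label{scal}
  \frac{d\ou}{\ou}=-\frac{\hat P'}{\Psi}\,d\zeta,\qquad \Psi=(2-\ga/2)\hat P+\hat M.
\end{equation}
The identity $P_{\ou}+M=-\ka^2M_V$ reads $\Psi-\ga\zeta\hat P'=-(\zeta-1)\hat M'$, whence
$$
  [(\zeta-1)\Psi]'=[\ga+(2+\ga/2)(\zeta-1)]\hat P'.
$$
By (\ref{PA}), both $\hat P'$ and $\Psi$ behave as positive multiples of $(\zeta-1)^{1/2}$ as $\zeta\to1$. It follows that
$\Psi>0$ on $(1,\zeta_*]$ and that $\hat P'/\Psi$ is bounded there. Consequently, a soliton which starts with
$\zeta_{\rm in}<\zeta_*$ on the background $\ou_{\rm in}$ meets the threshold at
\begin{equation}\label{ustar}
  \ou_*=\ou_{\rm in}\exp\Bigl(-\int_{\zeta_{\rm in}}^{\zeta_*}\frac{\hat P'}{\Psi}\,d\zeta\Bigr)>0.
\end{equation}
The integral remains finite as $\zeta_{\rm in}\to1$. Thus a decrease of the background by a certain factor, which depends
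only on $\ga$, is sufficient for all stable solitons.

Finally, the descent can be completed before the wave breaks. Choose $\ou_0>0$ so that the slope of $V_0(\ou_0(X))$ is
nowhere less than $-1/T_b$, and so that
$$
  V_0(\ou_0(X))=V_0(\ou_{\rm in})-X/T_b
$$
on an open interval where $\ou_0$ takes all values from $\ou_{\rm in}$ to $\ou_*$. The wave breaks at $T=T_b$. On its linear
part $\prt_XV_0(\ou)=-1/(T_b-T)$, so $dV_0(\ou)/dT=-\ka^2/(T_b-T)$ along the adiabatic path. Integration gives
\begin{equation}\label{ramp}
  T_*=T_b(1-e^{-\Gamma})<T_b,\qquad \Gamma=\int_{\ou_*}^{\ou_{\rm in}}\frac{V_0'(\ou)\,d\ou}{\ka^2},\qquad
  \ou_x(x_*,t_*)=-\frac{\eps e^{\Gamma}}{T_bV_0'(\ou_*)},
\end{equation}
where $\ka^2=(\zeta-1)V_0(\ou)$ is taken along the solution of Eq.~(\ref{scal}). Assumptions (A) and (B) are therefore
fulfilled for every stable initial soliton, and statements (i)--(iii) hold. Since $\alpha>0$, the soliton accelerates
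as it approaches the threshold, and then its velocity and amplitude jump upward. Equation (\ref{ks}) would predict a
smooth deceleration along the whole slope. This does not contradict the numerical tests of Ref.~\cite{ks-23}, which were
made for $\ga\leq2$.

\section{Conclusion}

We have obtained a description of a gKdV soliton on a large-scale wave which remains valid when the wave drives the soliton
out of its stability region. The adiabatic law holds until a time $\sim\eps^{-1/3}$ before the threshold. After that the
momentum $b\approx\frac12M_V^2\dot V$, shared by the soliton and its shelf, enters the balance at the leading order. The
velocity then obeys a Riccati equation and jumps with the delay $s_0/\Om$. All coefficients are expressed through the mass
and momentum of the soliton and the local slope of the background.

The estimates cover the jump until the velocity has changed by a small amount independent of $\eps$. They do not determine
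the final state of the pulse, which should depend on the nonlinearity far from the threshold. This question, and the
degenerate case $P_{VV}=0$, are not treated here.

\begin{thebibliography}{99}

\bibitem{mo-81} V. P. Maslov and G. A. Omel'yanov, Asymptotic soliton-form solutions of equations with small dispersion,
Russian Math. Surveys {\bf 36}(3), 73 (1981).

\bibitem{maiden-18} M. D. Maiden, D. V. Anderson, N. A. Franco, G. A. El, and M. A. Hoefer, Solitonic dispersive
hydrodynamics: Theory and observation, Phys. Rev. Lett. {\bf 120}, 144101 (2018).

\bibitem{acehl-23} M. J. Ablowitz, J. T. Cole, G. A. El, M. A. Hoefer, and X.-D. Luo, Soliton-mean field interaction in
Korteweg-de Vries dispersive hydrodynamics, Stud. Appl. Math. {\bf 151}, 795 (2023).

\bibitem{ks-23} A. M. Kamchatnov and D. V. Shaykin, Propagation of generalized Korteweg-de Vries solitons along
large-scale waves, Phys. Rev. E {\bf 108}, 054205 (2023); arXiv:2307.12321.

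\bibitem{el-05} G. A. El, Resolution of a shock in hyperbolic systems modified by weak dispersion, Chaos {\bf 15},
037103 (2005).

\bibitem{kamch-24} A. M. Kamchatnov, Asymptotic integrability and Hamilton theory of soliton's motion along large-scale
background waves, arXiv:2408.15662.

\bibitem{shaykin-26} D. Shaykin, Hamiltonian theory of motion of bright solitons and breathers of the focusing nonlinear
Schr\"odinger equation along a large-scale background, arXiv:2611.39996.

\bibitem{congy-25} T. Congy, G. El, S. Gavrilyuk, M. Hoefer, and K.-M. Shyue, Solitary wave-mean flow interaction in
strongly nonlinear dispersive shallow water waves, arXiv:2505.03252.

\bibitem{bmr-21} S. Benzoni-Gavage, C. Mietka, and L. M. Rodrigues, Modulated equations of Hamiltonian PDEs and dispersive
shocks, Nonlinearity {\bf 34}, 578 (2021); arXiv:1911.10067.

\bibitem{ds-06} S. I. Dejak and I. M. Sigal, Long-time dynamics of KdV solitary waves over a variable bottom,
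Commun. Pure Appl. Math. {\bf 59}, 869 (2006).

\bibitem{holmer-11} J. Holmer, Dynamics of KdV solitons in the presence of a slowly varying potential, Int. Math. Res.
Not. {\bf 2011}, 5367 (2011).

\bibitem{munoz-11} C. Mu\~noz, Soliton dynamics for generalized KdV equations in a slowly varying medium, Anal. PDE
{\bf 4}, 573 (2011).

\bibitem{hm-26} J. Holmer and N. Malik, Effective dynamics of gray solitons in a slowly varying momentum field,
arXiv:2611.40193.

\bibitem{bss-87} J. L. Bona, P. E. Souganidis, and W. A. Strauss, Stability and instability of solitary waves of
Korteweg-de Vries type, Proc. R. Soc. London A {\bf 411}, 395 (1987).

\bibitem{pg-96} D. E. Pelinovsky and R. H. J. Grimshaw, An asymptotic approach to solitary wave instability and critical
collapse in long-wave KdV-type evolution equations, Physica D {\bf 98}, 139 (1996).

\bibitem{ccp-07} A. Comech, S. Cuccagna, and D. E. Pelinovsky, Nonlinear instability of a critical traveling wave in the
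generalized Korteweg-de Vries equation, SIAM J. Math. Anal. {\bf 39}, 1 (2007); arXiv:math/0609010.

\bibitem{haberman-79} R. Haberman, Slowly varying jump and transition phenomena associated with algebraic bifurcation
problems, SIAM J. Appl. Math. {\bf 37}, 69 (1979).

\bibitem{ksz-01} M. Krupa and P. Szmolyan, Extending geometric singular perturbation theory to nonhyperbolic points---fold
and canard points in two dimensions, SIAM J. Math. Anal. {\bf 33}, 286 (2001).

\bibitem{pw-94} R. L. Pego and M. I. Weinstein, Asymptotic stability of solitary waves, Commun. Math. Phys. {\bf 164},
305 (1994).

\bibitem{mm-08} Y. Martel and F. Merle, Asymptotic stability of solitons of the gKdV equations with general nonlinearity,
Math. Ann. {\bf 341}, 391 (2008); arXiv:0706.1174.

\bibitem{mr-13} D. Masoero and A. Raimondo, Semiclassical limit for generalized KdV equations before the gradient
catastrophe, Lett. Math. Phys. {\bf 103}, 559 (2013).

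\bibitem{kato-83} T. Kato, On the Cauchy problem for the (generalized) Korteweg-de Vries equation, Adv. Math. Suppl.
Stud. {\bf 8}, 93 (1983).

\bibitem{pw-92} R. L. Pego and M. I. Weinstein, Eigenvalues, and instabilities of solitary waves, Philos. Trans. R. Soc.
London A {\bf 340}, 47 (1992).

\bibitem{en-00} K.-J. Engel and R. Nagel, {\it One-Parameter Semigroups for Linear Evolution Equations} (Springer,
New York, 2000).

\end{thebibliography}

\end{document}
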